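\documentclass[12pt]{article}
\usepackage{fullpage,amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{definition}{Definition}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\title{Spread Hypergraphs and Covers of Cylinder Intersections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $k>r\ge2$. We show that if the cliques of a $k$-partite $r$-uniform hypergraph have density at most $e^{-d}$, with $d$ large, then they have a fractional cover by slices of total weight at most $e^{d}$ and total density at most $e^{-d^c}$, where $c=c(r)>0$. A slice is a set described by one condition on $r$ coordinates and any number of conditions on fewer coordinates. Kelley and Lyu proved such a theorem for triangles in graphs and asked whether it extends to cylinder intersections with $k\ge4$ coordinates. The case $r=k-1$ gives this extension. The proof carries the Kelley--Meka method from graphs to hypergraphs of every uniformity, through a counting lemma and a regularity lemma with quasipolynomial bounds.
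\end{abstract}

\section{Introduction}

Since the work of Chung, Graham, and Wilson~\cite{CGW}, a standard way to count subgraphs has been to show that the edges of the host graph are evenly distributed. At density $p$, the classical arguments need the distribution to be accurate to within a power of $p$. The method of Kelley and Meka~\cite{KM} needs much less: it is enough to rule out an increase in density by a constant factor, provided that one does so on sets of quasipolynomially small size. This has led to progress on multiparty communication~\cite{KLM,KL}, Boolean matrix multiplication~\cite{AFKLM}, and the corners problem~\cite{JLLOS}. These arguments concern graphs. The subject of this paper is their extension to hypergraphs.

\subsection{Previous Results}

Let $V=V_1\times\dots\times V_k$ be a product of finite sets, and write $\Pb$ and $\E$ for the uniform probability and expectation. For $s\subseteq[k]$ let $V_s=\prod_{i\in s}V_i$, and let $x_s$ be the projection of $x\in V$ to $V_s$. An \emph{$r$-cylinder} is a set
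\[
\{x\in V:\ x_s\in E_s\text{ for all }|s|=r\},\qquad E_s\subseteq V_s .
\]
Thus an $r$-cylinder is the set of cliques of a $k$-partite $r$-uniform hypergraph. The $(k-1)$-cylinders are the \emph{cylinder intersections} of communication complexity.

Kelley, Lovett, and Meka~\cite{KLM} counted triangles in sparse graphs that have no large rectangle of increased density. Filmus, Hatami, Hosseini, and Kelman~\cite{FHHK} treated all fixed subgraphs. Kelley and Lyu then obtained a structure theorem. Their \emph{slices} in $V_1\times V_2\times V_3$ are the products of a set of pairs with a subset of the remaining coordinate.

\begin{thm}[\textbf{Kelley--Lyu~\cite{KL}}]\label{thm:KL}
Every cylinder intersection in $V_1\times V_2\times V_3$ of density at most $2^{-d}$ is covered by at most $2^{O(d)}\log|V|$ slices whose densities sum to at most $2^{-\Omega(\sqrt d)}\log|V|$.
\end{thm}

This resembles the triangle removal lemma. It allows more general covering sets, and in return its bounds are quasipolynomial instead of tower-type~\cite{Fox}. Kelley and Lyu asked whether Theorem~\ref{thm:KL} can be extended to $k\ge4$ coordinates, and more broadly how far the graph machinery behind it extends to hypergraphs.

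The classical hypergraph counting lemmas~\cite{Gowers,NRS} need two-sided estimates whose errors are at most a power of the density. The sparse counting lemma of Conlon, Fox, and Zhao~\cite{CFZ} needs a pseudorandom majorant. The recent counting lemma in~\cite{CC} bounds counts from above, whereas a covering theorem requires lower bounds.

\subsection{Our Results}

Our first contribution is the covering theorem for every number of coordinates and every uniformity.

\begin{definition}
An \emph{$r$-slice} is the intersection of an $(r-1)$-cylinder with a single set $\{x: x_s\in A\}$, where $|s|=r$ and $A\subseteq V_s$.
\end{definition}

For $k=3$ and $r=2$ these are exactly the slices of Theorem~\ref{thm:KL}.

\begin{thm}[\textbf{Main Result}]\label{thm:main}
For every $r\ge2$ there is $c>0$ such that the following holds for all $k>r$ and all $d\ge d_0(k)$. Every $r$-cylinder $F\subseteq V$ with $\Pb(F)\le e^{-d}$ has the property
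\begin{itemize}
\item \texttt{Cover}: there are weights $c_S\ge0$ on the $r$-slices such that
\[
1_F\le\sum_S c_S1_S\qquad\text{and}\qquad\sum_Sc_S\big(\Pb(S)+e^{-d}\big)\le e^{-d^c}.
\]
\end{itemize}
Consequently $F$ is covered by at most $2e^d\log(4|V|)$ $r$-slices whose densities sum to at most $2e^{-d^c}\log(4|V|)$.
\end{thm}

Our second contribution is the counting lemma on which this rests. Here is its simplest form.

\begin{thm}\label{thm:count}
For every $r\ge2$ there is $C$ such that the following holds for all $k>r$, all $m$ large in terms of $k$, and $1/m\le\eps\le1/3$. For $|s|=r$ let $E_s\subseteq V_s$ have density $p_s\ge e^{-m}$. Then the first property below implies the second.
\begin{itemize}
\item \texttt{Spread}: $|E_s\cap A|\le(1+\eps)p_s|A|$ for every $s$ and every $(r-1)$-cylinder $A\subseteq V_s$ of density at least $\exp(-m^C)$.
\item \texttt{Count}: $\Pb(x_s\in E_s\text{ for all }s)=(1+O_k(\eps))\prod_sp_s$.
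\end{itemize}
\end{thm}

One step of the proof resembles the method by which Lenz and Mubayi~\cite{LM} bound hypergraph eigenvalues. They repeatedly multiply a multilinear map by itself, and interpret the resulting power as a count of hypergraphs obtained by gluing copies along vertex classes (see also the reflections of~\cite{CHPS}). We take similar powers after replacing the product $ab$ of two edge weights by
\begin{equation}\label{eq:beta}
\beta(a,b)=\frac{3+3a+3b-ab}{8}.
\end{equation}
If $a$ and $b$ have mean $1$ and $ab$ has mean less than $1$, then $\beta(a,b)$ has mean greater than $1$, so its powers are large. On the other hand, $\beta$ differs from the positive kernel $(3+ab)/4$ only by an orthogonal reflection, which disappears in the last Cauchy--Schwarz step. A shortage of one hypergraph therefore forces an excess of another, and \texttt{Spread} forbids an excess.

\begin{remarks}\hspace{1cm}
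\begin{itemize}
\item Taking some $E_s$ equal to $V_s$, Theorem~\ref{thm:count} counts copies of any fixed $r$-uniform hypergraph.
\item Kelley and Lyu suggest two narrower classes of covering sets for $k\ge4$: slice functions, which split off one coordinate, and generalized rectangles, which are products over a partition of $[k]$ into two nonempty parts. We do not decide whether these suffice. Proposition~\ref{prop:barrier} shows that, already for $k=4$, \texttt{Cover} with either class would give a quasipolynomial triangle removal lemma.
\item The exponent $c$ is small and has not been optimized. For $k=3$, Theorem~\ref{thm:KL} has a better one.
\item The telescoping in Lemma~\ref{lem:upper} is the sifting argument of~\cite{KLM}. The duality in Section~\ref{sec:cover}, and the idea of trading density against size at a fixed rate, come from~\cite{KL}. Using a separate scale for each face size is standard in hypergraph regularity~\cite{Gowers,NRS}.
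\end{itemize}
\end{remarks}

Section~\ref{sec:defs} defines spread complexes and the patterns that we count in them. Section~\ref{sec:eig} defines a largest eigenvalue for a measure on $V$. Section~\ref{sec:count} proves the counting lemma, Section~\ref{sec:reg} builds a spread complex from an eigenvector, and Section~\ref{sec:cover} deduces Theorem~\ref{thm:main}. Logarithms are natural.

\section{Complexes and Patterns}\label{sec:defs}

Fix $k>r\ge2$. Implied constants depend only on $k$, and $m$ is a real number that is sufficiently large in terms of $k$. Put $\Lambda=240r4^r$ and, for $0\le j\le r$,
\[
m_j=m^{4\Lambda^{r-j}},\qquad \eps_j=m_j^{-10},\qquad B_j=m_j^{1/10},\qquad d=m_0 .
\]
So $m_{j-1}=m_j^\Lambda$. We prove the theorems with $C=4\Lambda^r$ and $c=1/C$, so that $m=d^c$.

A function on $V_s$ is also regarded as a function on $V$. For $h:V\to\mathbb R$ and $A\subseteq V$ write $h(A)=\E\,h1_A$, and let $h|_s$ be the average of $h$ over the coordinates outside $s$. Index sets $s,\tau\subseteq[k]$ are always nonempty. Every $[0,1]$-valued function is an average of indicator functions. Hence an inequality that is affine in each of several functions holds for $[0,1]$-valued functions once it holds for indicators. We call this \emph{extending by averaging}.

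\begin{definition}
A \emph{$j$-complex}, where $j\le r$, is a family of functions $f_s:V_s\to[\eps_{|s|},e^{m_{|s|}}]$, one for each $s$ with $|s|\le j$. Put
\[
f_{\partial s}=\prod_{\tau\subsetneq s}f_\tau,\qquad K_i=\prod_{|s|\le i}f_s .
\]
A \emph{test on $s$} is a product $\phi=\prod_{\tau\subsetneq s}\phi_\tau$ with $\phi_\tau:V_\tau\to[e^{-B_{|\tau|}/|s|},1]$. The complex is \emph{$\eps$-spread} if for all $|s|\le j$ and all tests $\phi$ on $s$,
\[
\E f_sf_{\partial s}\ge1-\eps\qquad\text{and}\qquad \E f_sf_{\partial s}\phi\le e^{\eps}\,\E f_{\partial s}\phi .
\]
\end{definition}

Note that $|\log f_s|\le m_{|s|}$.

\begin{definition}
A \emph{pattern} $H$ for a $j$-complex is a finite family of nonempty sets of size at most $j$, called \emph{faces}, which is closed under taking nonempty subsets. Each vertex has a \emph{type} in $[k]$, and the vertices of a face have distinct types. Give each vertex of type $i$ an independent uniform value in $V_i$. For a face $\sigma$ with set of types $s$, let $f_\sigma$ be $f_s$ evaluated at the values of the vertices of $\sigma$. Define
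\[
t(H)=\E\prod_{\sigma\in H}f_\sigma .
\]
The \emph{degree} of a face is the number of faces that properly contain it. The pattern is \emph{admissible} if every face $\tau$ has degree at most $B_{|\tau|}^{1/2}$.
\end{definition}

Let $\Sigma_j$ be the pattern of all nonempty subsets of $[k]$ of size at most $j$, so that $t(\Sigma_j)=\E K_j$. Any pattern with at most $2k$ vertices is admissible, and so is any subpattern of an admissible pattern.

\section{The Largest Eigenvalue of a Measure}\label{sec:eig}

Call a function $\rho:V\to[0,\infty)$ \emph{evasive} if
\begin{equation}\label{eq:evasive}
\E\rho\ge e^{-m}\qquad\text{and}\qquad\rho(S)\le\Pb(S)+e^{-d}\quad\text{for every $r$-slice $S$}.
\end{equation}
Fix such a function. Note that $\E\rho\le2$. Extending by averaging, $\E\rho h\le\E h+e^{-d}$ whenever $h$ is the indicator of an $r$-slice times a product of $[0,1]$-valued functions of fewer than $r$ coordinates.

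As in~\cite{LM}, the eigenvalue is the largest normalized correlation with a product function. Our normalization treats each face size on its own scale. Put $W_0=0$, $W_r=1$, and for $1\le j<r$,
\[
W_j=m_j^{-1/2},\qquad\theta_j=m_j^{-2},\qquad a_j=1-(1-\theta_j)W_j .
\]
Let $w_i=W_{i+1}-W_i$ for $0\le i<r$. These numbers sum to $1$, and $w_{j-1}\ge m_j^{-1/2}/2$. Also $a_j\ge1/2$.

\begin{definition}
For a family $g$ of functions $g_s:V_s\to[0,1]$, $|s|<r$, put $G_i=\prod_{|s|\le i}g_s$ and $Z_i=\E G_i$, so that $G_0=Z_0=1$. The \emph{largest eigenvalue} of $\rho$ is
\begin{equation}\label{eq:eig}
\lambda=\max_{g:\ Z_{r-1}\ge e^{-d}}\ \frac{\E\,\rho\prod_{|s|<r}g_s^{a_{|s|}}}{\prod_{i<r}Z_i^{w_i}} .
\end{equation}
A family attaining the maximum has property \texttt{Eig}.
\end{definition}

The maximum exists by compactness, and $g\equiv1$ shows that $\lambda\ge e^{-m}$. From now on fix $g$ with property \texttt{Eig}. Define probability densities
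\[
\nu_i=\frac{G_i}{Z_i},\qquad \mu=\frac{\rho\prod_sg_s^{a_{|s|}}}{\lambda\prod_iZ_i^{w_i}} .
\]

\begin{lemma}\label{lem:eig}
The following hold.
\begin{itemize}
\item[(i)] $Z_{r-1}\ge e^{-m_1^3}$ and $\mu\le e^{2m_1^3}\rho\,G_{r-1}^{1/2}$.
\item[(ii)] Let $A_s\subseteq V_s$ for $|s|<r$, and put $A^{(i)}=\{x:x_s\in A_s\text{ for all }|s|\le i\}$. Then
$\mu(A^{(r-1)})\le\prod_{i<r}\nu_i(A^{(i)})^{w_i}+e^{-d/3}$.
\item[(iii)] Every $r$-slice $S$ satisfies $\mu(S)\le e^m\prod_{i<r}\nu_i(S)^{w_i}+e^{-d/3}$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $h=\prod_sg_s^{a_{|s|}}$. With $a_0=1$ and $a_r=0$ we have $h=\prod_iG_i^{a_i-a_{i+1}}$, where the exponents are positive and sum to $1$. H\"older's inequality gives
\[
\E h\le\prod_{i<r}Z_i^{a_i-a_{i+1}}=\prod_{i<r}Z_i^{w_i}\prod_{j=1}^{r-1}\Big(\frac{Z_j}{Z_{j-1}}\Big)^{\theta_jW_j}\le Z_{r-1}^{\theta_1W_1}\prod_{i<r}Z_i^{w_i}.
\]
Since $\E h\ge Z_{r-1}\ge e^{-d}$, evasiveness gives $\E\rho h\le2\E h$. Thus $e^{-m}\le\lambda\le2Z_{r-1}^{\theta_1W_1}$, and the first part of (i) follows from $\theta_1W_1=m_1^{-5/2}$. The denominator of $\mu$ is therefore at least $e^{-2m_1^3}$. As $h\le G_{r-1}^{1/2}$, the second part follows.

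For (ii), replace each $g_s$ by $g_s1_{A_s}$. If the new family is allowed in \eqref{eq:eig}, then its value is $\lambda\mu(A^{(r-1)})/\prod_i\nu_i(A^{(i)})^{w_i}$, and this is at most $\lambda$. Otherwise $G_{r-1}(A^{(r-1)})<e^{-d}$. Then (i), evasiveness, and Cauchy--Schwarz give
\[
\mu(A^{(r-1)})\le e^{2m_1^3}(e^{-d/2}+e^{-d})\le e^{-d/3}.
\]

For (iii), note that $h\le\prod_iG_i^{w_i}$. Evasiveness and H\"older's inequality give $\E\rho h1_S\le\prod_iG_i(S)^{w_i}+e^{-d}$. Now divide by the denominator of $\mu$.
\end{proof}

To use these inequalities at level $j$, we subtract the contribution of the levels $i\ge j$. For $1\le j\le r$ define
\[
\pi_j=\frac1{W_j}\Big(\mu-\sum_{i=j}^{r-1}w_i\nu_i\Big).
\]
Then $\pi_j\le\mu/W_j$ and $\pi_r=\mu$. The function $\pi_j$ may take negative values, but its marginals on $j$ coordinates do not. Put $\zeta=e^{-d/4}$.

\begin{lemma}\label{lem:pi}
Let $1\le j\le r$.
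\begin{itemize}
\item[(i)] If $|s|=j<r$, then $\pi_j|_s=(1-\theta_j)\mu|_s+\theta_j\omega_s$ for a probability density $\omega_s$ supported on $\{g_s=1\}$.
\item[(ii)] Let $\phi_s:V_s\to[0,1]$ for $|s|\le j$, and put $\Phi_i=\prod_{|s|\le i}\phi_s$. Then
\[
\E\pi_j\Phi_j\le(1+\eps_j^2)\,\E\nu_{j-1}\Phi_{j-1}+\sum_{i=0}^{j-2}e^{-B_{i+1}^2}\,\E\nu_i\Phi_i+\zeta .
\]
\item[(iii)] Every $r$-slice $S$ satisfies
$\pi_j(S)\le e^{m_j/10}\nu_{j-1}(S)+\sum_{i=0}^{j-2}\frac{w_i}{W_j}\nu_i(S)+\zeta$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:eig}(i), the constraint on $Z_{r-1}$ in \eqref{eq:eig} is slack. If $g_s(y)>0$, then the derivative of the logarithm of the quotient with respect to $\log g_s(y)$ is a positive multiple of
\[
\xi(y)=a_j\mu|_s(y)-\sum_{i\ge j}w_i\nu_i|_s(y).
\]
So $\xi(y)=0$ if $0<g_s(y)<1$, and $\xi(y)\ge0$ if $g_s(y)=1$. If $g_s(y)=0$ then every term of $\xi(y)$ vanishes. Since $\E\xi=\theta_jW_j$, part (i) holds with $\omega_s=\xi/(\theta_jW_j)$.

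For the other parts we use the weighted AM--GM inequality in the form
\begin{equation}\label{eq:amgm}
\prod_ib_i^{w_i}\prod_iz_i^{w_i}\le\sum_iw_ib_iz_i .
\end{equation}
In (ii) we may assume by averaging that $\phi_s=1_{A_s}$. Apply Lemma~\ref{lem:eig}(ii), with $A_s=V_s$ for $|s|>j$. If $j=r$, first discard the factors with $|s|=r$, which is allowed because $\pi_r\ge0$. Take $b_i=1$ for $i\ge j$ and $b_i=e^{-B_{i+1}^2}$ for $i\le j-2$, and choose $b_{j-1}$ so that $\prod_i b_i^{w_i}=1$. Then
\[
\log b_{j-1}=\sum_{i\le j-2}\frac{w_iB_{i+1}^2}{w_{j-1}}\le2r\,m_{j-1}^{-3/10}m_j^{1/2}\le\eps_j^2/2 .
\]
Apply \eqref{eq:amgm}, move the terms with $i\ge j$ to the left, and divide by $W_j$. This proves (ii). Part (iii) follows in the same way from Lemma~\ref{lem:eig}(iii), with $b_{j-1}=e^{m/w_{j-1}}\le e^{m_j/10}$ and all other $b_i$ equal to $1$.
\end{proof}

\section{\texttt{Spread} $\Rightarrow$ \texttt{Count}}\label{sec:count}

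Throughout this section $f$ is an $\eps$-spread $j$-complex with $\eps_j\le\eps\le1$. Our goal is the following counting lemma.

\begin{prop}\label{prop:count}
Every pattern $H\subseteq\Sigma_j$ satisfies $t(H)=1+O(\eps)$.
\end{prop}

\subsection{Upper bounds for patterns}

\begin{lemma}\label{lem:upper}
Let $\sigma$ be a maximal face of an admissible pattern $H$. Let $\psi=\prod_{\tau\in H-\sigma}\psi_\tau$, where $\psi_\tau$ depends only on the vertices of $\tau$ and $e^{-B_{|\tau|}/(|\sigma|+1)}\le\psi_\tau\le1$. Then
\[
\E\,\psi\prod_{\tau\in H}f_\tau\le e^\eps\,\E\,\psi\prod_{\tau\in H-\sigma}f_\tau .
\]
In particular, $t(H)\le e^{\eps|H|}$.
\end{lemma}

\begin{proof}
Fix the values of the vertices outside $\sigma$. For each nonempty $\tau\subsetneq\sigma$, multiply $\psi_\tau$ by the factors $f_{\tau'}\psi_{\tau'}$ for all faces $\tau'\ne\tau$ with $\tau'\cap\sigma=\tau$. The result is a function of the vertices of $\tau$ whose logarithm ranges over an interval of length at most
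\[
\frac{B_{|\tau|}}{|\sigma|+1}+3m_{|\tau|+1}B_{|\tau|}^{1/2}\le\frac{B_{|\tau|}}{|\sigma|}.
\]
So the product of these functions is a constant times a test. As $\sigma$ is maximal, the only other nonconstant factors are the $f_\tau$ with $\tau\subseteq\sigma$. The definition of spread now gives the inequality. For the last statement, delete the faces one at a time.
\end{proof}

\subsection{Powers of patterns}

Let $H_0\subseteq\Sigma_j$ have distinct maximal faces $s$ and $s'$, and put $Q=s\cup s'$. A face is \emph{inner} if its set of types lies in $s$ or in $s'$, and \emph{outer} otherwise.

\begin{definition}
A \emph{marked pattern of order $n$} is a pattern $H$ in which every face has the type set of a face of $H_0$, each type set occurs at most $n$ times, and the faces of types $s$ and $s'$ are arranged in $n$ pairs $(\sigma_1,\sigma'_1),\dots,(\sigma_n,\sigma'_n)$. Define $\tilde t(H)$ in the same way as $t(H)$, but with $\beta(f_{\sigma_l},f_{\sigma'_l})$ from \eqref{eq:beta} in place of $f_{\sigma_l}f_{\sigma'_l}$ for each $l$.
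\end{definition}

Thus $H_0$ is a marked pattern of order $1$. The next lemma removes its outer faces by taking powers.

\begin{lemma}\label{lem:power}
There is a marked pattern $H_*$ of some order $n$, with only inner faces, in which every face $\tau$ has degree at most $B_{|\tau|}^{1/2}/2$ and
\[
|\tilde t(H_0)|\le e^{O(\eps)}|\tilde t(H_*)|^{1/n}.
\]
\end{lemma}

\begin{proof}
Sort the outer faces $\tau$ of $H_0$ into classes according to the pair $(i,I)=(|\tau|,\tau\cap Q)$. There are at most $r4^r$ classes. We perform one step for each class, in order of nonincreasing $i$.

Let $H$ be the current marked pattern, of order $n$, and let $(i,I)$ be the next class. Put $Y=I\cup([k]\setminus Q)$ and choose an even integer $L\in[m_i^{11},2m_i^{11}]$. Form $H'$ by gluing $L$ copies of $H$ along the vertices with types in $Y$, and then deleting the faces whose type sets belong to the class. No larger outer faces remain, so the deleted faces are maximal and $H'$ is a pattern. Let $\tau$ be a member of the class. Since $s$ is maximal in $H_0$ and $\tau$ is outer, neither contains the other. Therefore
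\begin{equation}\label{eq:Y}
s\not\subseteq Y\qquad\text{and}\qquad|s\cap Y|=|s\cap\tau|<i,
\end{equation}
and the same holds for $s'$. Every marked face thus has $L$ distinct copies, and $H'$ is a marked pattern of order $Ln$.

We next check degrees. A degree grows by a factor of at most $L$ in this step. It can grow only for a face with types in $Y$ that lies in a face $\sigma$ having a type outside $Y$. Such a face has fewer than $i$ vertices: if $\sigma$ is outer this is because $|\sigma|\le i$, and if $\sigma$ is inner it follows from \eqref{eq:Y}. So at all times a face of size $l<r$ has degree at most
\[
2^k\big(2m_{l+1}^{11}\big)^{r4^r}\le\tfrac12m_{l+1}^{12r4^r}=\tfrac12B_l^{1/2}.
\]
In particular all the patterns that arise are admissible.

Let $y$ denote the values of the vertices with types in $Y$. Let $D(y)$ be the product of the weights of the deleted faces, and let $R(y)$ be the product of the weights of the other faces with types in $Y$. Both are positive. Let $X(y)$ be the average of the product of all remaining factors, given $y$. Then $\tilde t(H)=\E DRX$ and $\tilde t(H')=\E RX^L$. By H\"older's inequality and Lemma~\ref{lem:upper},
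\[
|\tilde t(H)|^L\le(\E DR)^{L-1}\,\E DRX^L\le e^{2^kn\eps L}\,e^{2^knm_i}\,\tilde t(H').
\]
As $m_i/L\le\eps_i\le\eps$, we get $|\tilde t(H)|^{1/n}\le e^{O(\eps)}\tilde t(H')^{1/(Ln)}$. Combining these inequalities over all steps proves the lemma.
\end{proof}

\subsection{Lower bounds from upper bounds}

\begin{lemma}\label{lem:reflect}
The pattern $H_*$ of Lemma~\ref{lem:power} satisfies $|\tilde t(H_*)|\le e^{O(\eps n)}$.
\end{lemma}

\begin{proof}
Put
\[
v(a)=\frac12\begin{pmatrix}\sqrt3\\ a\end{pmatrix},\qquad J=\frac12\begin{pmatrix}1&\sqrt3\\ \sqrt3&-1\end{pmatrix}.
\]
The matrix $J$ is orthogonal, and
\[
\langle v(a),Jv(b)\rangle=\beta(a,b),\qquad\langle v(a),v(b)\rangle=\frac{3+ab}4 .
\]
Let $y$, $z$, and $z'$ be the values of the vertices with types in $s\cap s'$, $s\setminus s'$, and $s'\setminus s$. No face involves both $z$ and $z'$. So the product of the weights of the unmarked faces has the form $R(y)T(y,z)T'(y,z')$, where $R$ collects the faces that involve only $y$. Define
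\[
U(y)=\E_z\,T(y,z)\bigotimes_{l=1}^nv(f_{\sigma_l}),\qquad U'(y)=\E_{z'}\,T'(y,z')\bigotimes_{l=1}^nv(f_{\sigma'_l}).
\]
Since $J^{\otimes n}$ is orthogonal, Cauchy--Schwarz gives
\[
|\tilde t(H_*)|=\big|\E R\,\langle U,J^{\otimes n}U'\rangle\big|\le\big(\E R\|U\|^2\big)^{1/2}\big(\E R\|U'\|^2\big)^{1/2}.
\]
Let $\bar z$ be an independent copy of $z$, and let $\bar\sigma_l$ be the corresponding copy of $\sigma_l$. It is a new face because $s\not\subseteq s'$. Then
\[
\E R\|U\|^2=\E\,R(y)T(y,z)T(y,\bar z)\prod_{l=1}^n\Big(\frac34+\frac14f_{\sigma_l}f_{\bar\sigma_l}\Big).
\]
Expanding the product gives a convex combination of numbers $t(H)$. Each $H$ that occurs has at most $2^{k+1}n$ faces, and it is admissible because degrees have at most doubled. By Lemma~\ref{lem:upper}, $\E R\|U\|^2\le e^{O(\eps n)}$. The same argument applies to $U'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
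The upper bound is Lemma~\ref{lem:upper}. We prove the lower bound by induction on $|H|\le2^k$. If $H$ is empty then $t(H)=1$. If $H$ has one maximal face then $t(H)\ge1-\eps$ by definition. Otherwise choose distinct maximal faces $s$ and $s'$. Lemmas~\ref{lem:power} and~\ref{lem:reflect} give
\[
\frac{3t(H-s-s')+3t(H-s')+3t(H-s)-t(H)}8=\tilde t(H)\le1+O(\eps).
\]
The three smaller patterns have $t\ge1-O(\eps)$ by induction. Hence $t(H)\ge9-8-O(\eps)$.
\end{proof}

\begin{cor}\label{cor:count}
If $j=r$, then $\E K_{r-1}\prod_{|s|=r}(f_s-\eps_r)=1+O(\eps)$.
\end{cor}

\begin{proof}
The left side lies between $t(\Sigma_r)-\eps_r\sum_{|s|=r}t(\Sigma_r-s)$ and $t(\Sigma_r)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
Put $f_s=1_{E_s}/p_s+\eps_r$ for $|s|=r$, and $f_s=1$ for $|s|<r$. Let $|s|=r$ and let $\phi$ be a test on $s$. Extending \texttt{Spread} by averaging,
\[
\E1_{E_s}\phi/p_s\le(1+\eps)\E\phi+e^{m-d}\le(1+2\eps)\E\phi,
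\]
because $\phi\ge e^{-2^rB_1}$. So $f$ is a $3\eps$-spread $r$-complex, and Corollary~\ref{cor:count} gives \texttt{Count}.
\end{proof}

\section{\texttt{Eig} $\Rightarrow$ \texttt{Spread}}\label{sec:reg}

In this section we prove the regularity lemma. We keep the notation of Section~\ref{sec:eig}.

\begin{prop}\label{prop:reg}
For every evasive $\rho$ there is a $2\eps_r$-spread $r$-complex $f$ such that, for $|s|=r$, we have $f_s=\eps_r$ wherever $\rho|_s=0$.
\end{prop}

We construct $f$ one level at a time. Lemma~\ref{lem:pi} compares $\pi_j$ with $\nu_{j-1}$, whereas the definition of spread involves the weights $f_\tau$. So after constructing each level $j<r$, we use the counting lemma to show that $K_j$ is close to $\nu_j$.

Suppose that $f_s$ has been defined for $|s|\le j$, where $j<r$. Put $\ell_j=\log(\nu_j/K_j)$. The \emph{label} of a point of $V_s$ is $\lfloor d\log(g_s/f_s)\rfloor$ if $g_s\ge e^{-d}$ at that point, and $*$ otherwise. The labels of $x_s$ for all $|s|\le j$ partition $V$ into $j$-cylinders, which we call \emph{$j$-cells}. Their number is at most some $N=d^{O(1)}$, so $\log N=O(\log m)$. On a $j$-cell with no label $*$, the function $\ell_j$ varies by $O(1/d)$.

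Put $\delta_j=m_j^{-1/20}$. We prove the following statements by induction on $j$.
\begin{itemize}
\item[(A$_j$)] The $j$-complex $(f_s)_{|s|\le j}$ is $2\eps_j$-spread.
\item[(B$_j$)] If $j<r$, then $\E\mu\ell_j\le O(1/m_j)$.
\item[(C$_j$)] If $j<r$, then there is a union $\Gamma_j$ of $j$-cells such that $|\ell_j|\le\delta_j$ on $\Gamma_j$, $\mu(V\setminus\Gamma_j)\le\delta_j$, and $K_j(V\setminus\Gamma_j)\le\delta_j$.
\end{itemize}
For $j=0$ we have $\nu_0=K_0=1$, and we take $\Gamma_0=V$. Now let $1\le j\le r$, assume the statements for all smaller indices, and write $\pi=\pi_j$.

\subsection{Constructing the next level}

Let $\Gamma=\bigcap_{i<j}\Gamma_i$. This is a union of $(j-1)$-cells, and $\mu(V\setminus\Gamma)\le2\delta_{j-1}$. For $|s|=j$ define
\[
q'_s=\min\big(\pi|_s,\ \max((\pi1_\Gamma)|_s,0)\big),\qquad q_s=\min\big(q'_s,\ e^{m_j-1}f_{\partial s}\big),\qquad f_s=\frac{q_s}{f_{\partial s}}+\eps_j .
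\]
Here $\pi|_s$ is a probability density, by Lemma~\ref{lem:pi}(i) if $j<r$ and because $\pi=\mu$ if $j=r$. Thus $\eps_j\le f_s\le e^{m_j}$.

\begin{proof}[Proof of (A$_j$)]
We first show that $\E q_s\ge1-\eps_j$. Since $\pi\le\mu/W_j$, we have
\[
(\pi1_\Gamma)|_s\ge\pi|_s-(\mu1_{V\setminus\Gamma})|_s/W_j .
\]
Hence $\E q'_s\ge1-2\delta_{j-1}/W_j\ge1-\eps_j^2$. Let $X=\{x:q'_s(x_s)>q_s(x_s)\}$, so that $f_{\partial s}(X)\le e^{1-m_j}$. Write $K_{j-1}|_s=f_{\partial s}h$. Then $\E f_{\partial s}h^2$ is the value of $t$ on two copies of $\Sigma_{j-1}$ glued along $s$, which is $O(1)$ by Lemma~\ref{lem:upper}. Cauchy--Schwarz gives $K_{j-1}(X)=O(e^{-m_j/2})$. Apply Lemma~\ref{lem:pi}(iii) to the intersection of $X$ with each $(j-1)$-cell in $\Gamma$, and add the results. As $\nu_{j-1}\le2K_{j-1}$ on $\Gamma$,
\[
q'_s(X)\le\pi(X\cap\Gamma)\le2e^{m_j/10}K_{j-1}(X)+W_{j-1}/W_j+N\zeta\le\eps_j^2 .
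\]
So $\E f_sf_{\partial s}\ge\E q_s\ge1-\eps_j$.

Next let $\phi=\prod_{\tau\subsetneq s}\phi_\tau$ be a test on $s$, and let $\phi^{(i)}$ be the product of its factors with $|\tau|\le i$. Let $P\subseteq\Gamma$ be a $(j-1)$-cell. Apply Lemma~\ref{lem:pi}(ii) to the product $1_{\{q_s>0\}}1_P\,\phi$, writing $1_P$ as the product of the indicators of its labels. For each $i<j$, the $i$-cell containing $P$ lies in $\Gamma_i$, so $\nu_i\le e^{\delta_i}K_i$ on that cell. Summing over $P$ gives
\[
\E q_s\phi\le\E\,\pi1_\Gamma1_{\{q_s>0\}}\phi\le(1+\eps_j^2)e^{\delta_{j-1}}\E K_{j-1}\phi+2N\sum_{i=0}^{j-2}e^{-B_{i+1}^2}\E K_i\phi^{(i)}+N\zeta .
\]
The lower bounds on the weights and on the factors of a test give $K_{j-1}\phi\ge e^{-O(B_{i+1})}K_i\phi^{(i)}$ for $i\le j-2$, and also $K_{j-1}\phi\ge e^{-O(B_1)}$. Therefore
\[
\E q_s\phi\le(1+O(\eps_j^2))\,\E K_{j-1}\phi .
\]
Now use Lemma~\ref{lem:upper} and (A$_{j-1}$), with $\psi=\phi$, to delete the faces of $\Sigma_{j-1}$ that are not contained in $s$, largest first. The lemma applies because these faces have size less than $|s|$. We obtain $\E K_{j-1}\phi\le e^{O(\eps_{j-1})}\E f_{\partial s}\phi$. Altogether
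\[
\E f_sf_{\partial s}\phi\le\big(1+\eps_j+O(\eps_j^2)\big)\E f_{\partial s}\phi\le e^{2\eps_j}\,\E f_{\partial s}\phi .
\]
The conditions for smaller faces follow from (A$_{j-1}$).
\end{proof}

\subsection{Comparing the complex with the eigenvector}

Assume now that $j<r$. By (A$_j$), the results of Section~\ref{sec:count} apply to the $j$-complex just constructed.

\begin{lemma}\label{lem:trim}
There is a function $\tilde K$ such that $0\le\tilde K\le K_j1_{\Gamma_{j-1}}$, $\tilde K|_s\le\pi|_s$ for all $|s|=j$, and $\E\tilde K=1-p$ with $0\le p=O(m_j^{-5})$.
\end{lemma}

\begin{proof}
Let $|s|=j$ and write $K_j|_s=f_sf_{\partial s}h$. Proposition~\ref{prop:count} shows that $\E f_sf_{\partial s}$ and $\E f_sf_{\partial s}h$ are $1+O(\eps_j)$. Lemma~\ref{lem:upper}, applied to two copies of $\Sigma_j$ glued along $s$, gives $\E f_sf_{\partial s}h^2\le1+O(\eps_j)$. Thus $\E f_sf_{\partial s}(h-1)^2=O(\eps_j)$. Moreover $\E\big|f_sf_{\partial s}-\pi|_s\big|=O(\eps_j)$, since $q_s\le\pi|_s$ and $\E q_s\ge1-\eps_j$. By Cauchy--Schwarz,
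\begin{equation}\label{eq:marginal}
\E\big|K_j|_s-\pi|_s\big|=O(\eps_j^{1/2})=O(m_j^{-5}).
\end{equation}

Let $P$ be a $(j-1)$-cell. In each of the label indicators whose product is $1_P$, replace the value $0$ by $\eps_j/N$. The new product $\psi$ satisfies $1_P\le\psi\le1_P+\eps_j/N$. Since $\log(N/\eps_j)=O(\log m)$, we may use Lemma~\ref{lem:upper} to delete the faces of size $j$. This gives
\[
K_j(P)\le\E K_j\psi\le2\,\E K_{j-1}\psi\le2K_{j-1}(P)+O(\eps_j/N).
\]
Summing over the cells outside $\Gamma_{j-1}$ and using (C$_{j-1}$), we find $K_j(V\setminus\Gamma_{j-1})=O(\eps_j)$. Put
\[
\tilde K=K_j1_{\Gamma_{j-1}}\prod_{|s|=j}\min\Big(1,\frac{\pi|_s}{K_j|_s}\Big).
\]
Then $\tilde K|_s\le\pi|_s$, and in particular $p\ge0$. The upper bound on $p$ follows from $\E K_j=1+O(\eps_j)$, the bound on $K_j(V\setminus\Gamma_{j-1})$, and \eqref{eq:marginal}.
\end{proof}

\begin{proof}[Proof of (B$_j$)]
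Let $M=\log(Z_{j-1}/Z_j)\ge0$ and
\[
u=M+\sum_{|s|=j}(\log g_s-\log f_s).
\]
This function is finite on the supports of $\mu$ and $\tilde K$, and $\ell_j=\ell_{j-1}+u$ on the support of $\mu$. On $\Gamma_{j-1}$ we have $K_je^u=K_{j-1}\nu_j/\nu_{j-1}\le e^{\delta_{j-1}}\nu_j$. Since $u\le e^u-1$,
\begin{equation}\label{eq:u}
\E\tilde Ku\le e^{\delta_{j-1}}-(1-p)=O(m_j^{-5}).
\end{equation}

We compare $\E\tilde Ku$ with $(1-\theta_j)\E\mu u$ term by term. First, $(1-p)M\ge(1-\theta_j)M$. Second, $\log g_s\le0$, so Lemmas~\ref{lem:trim} and~\ref{lem:pi}(i) give
\[
\E\tilde K\log g_s\ge\E\,\pi|_s\log g_s=(1-\theta_j)\E\mu\log g_s .
\]
Third, the same lemmas give $\E\big|\tilde K|_s-(1-\theta_j)\mu|_s\big|\le p+\theta_j$, and so
\[
\E\tilde K\log f_s\le(1-\theta_j)\E\mu\log f_s+(p+\theta_j)m_j .
\]
Together with \eqref{eq:u}, these show that $(1-\theta_j)\E\mu u\le O(1/m_j)$. Now (B$_j$) follows from (B$_{j-1}$).
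\end{proof}

\begin{proof}[Proof of (C$_j$)]
Call a $j$-cell $P$ \emph{heavy} if $\mu(P)\ge\zeta^{1/2}$, and \emph{light} otherwise. On a cell with a label $*$ we have $G_j<e^{-d}$ and $1+|\ell_j|\le2\log(1/G_j)$. By Lemma~\ref{lem:eig}(i), all such cells together contribute at most $4de^{2m_1^3-d/2}\le\zeta$ to $\E\mu(1+|\ell_j|)$. In particular they are light. On every other cell $|\ell_j|=O(d)$. Hence the light cells contribute at most $1/d$ to $\E\mu(1+|\ell_j|)$.

In the rest of the proof, sums over $P$ run over the heavy cells. For a function $h\ge0$ that has positive mass on each of them, put
\[
D(h)=\sum_P\mu(P)\log\frac{\mu(P)}{h(P)} .
\]
The inequality $x\log(x/y)\ge x-y+(\sqrt x-\sqrt y)^2$ gives
\begin{equation}\label{eq:hellinger}
D(h)\ge1-\frac1d-\E h+\sum_P\Big(\sqrt{\mu(P)}-\sqrt{h(P)}\Big)^2 .
\end{equation}

For heavy $P$, Lemma~\ref{lem:eig}(ii) gives $(1-\zeta^{1/2})\mu(P)\le\prod_{i\ge j}\nu_i(P)^{w_i}$. The exponents here sum to $1-W_j$. Take logarithms, multiply by $\mu(P)$, and sum over $P$. Since a distribution on $N$ points has entropy at most $\log N$,
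\[
\sum_{i\ge j}w_iD(\nu_i)\le W_j\log N+2\zeta^{1/2}.
\]
By \eqref{eq:hellinger}, each $D(\nu_i)$ is at least $-1/d$. Therefore
\[
D(\nu_j)\le O\big(m_j^{-1/2}m_{j+1}^{1/2}\log m\big)\le m_j^{-1/3}.
\]
On a heavy cell, $\ell_j=\log(\nu_j(P)/K_j(P))+O(1/d)$. So (B$_j$) gives
\[
D(K_j)\le D(\nu_j)+\E\mu\ell_j+O(1/d)\le2m_j^{-1/3}.
\]
We have $\E\nu_j=1$ and $\E K_j\le1+O(\eps_j)$. By \eqref{eq:hellinger} and Cauchy--Schwarz,
\[
\sum_P\big(|\mu(P)-\nu_j(P)|+|\mu(P)-K_j(P)|\big)=O(m_j^{-1/6}).
\]
Let $\Gamma_j$ be the union of the heavy cells whose term in this sum is at most $m_j^{-1/12}\mu(P)$. Then $|\ell_j|=O(m_j^{-1/12})$ on $\Gamma_j$, and $\mu(\Gamma_j)\ge1-O(m_j^{-1/12})$. It follows that $K_j(\Gamma_j)\ge1-O(m_j^{-1/12})$, and hence $K_j(V\setminus\Gamma_j)=O(m_j^{-1/12})$. All these errors are less than $\delta_j$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reg}]
The induction is complete, and (A$_r$) says that $f$ is $2\eps_r$-spread. For $|s|=r$ we have $q_s\le\mu|_s$, so $f_s=\eps_r$ wherever $\rho|_s=0$.
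\end{proof}

\section{\texttt{Count} $\Rightarrow$ \texttt{Cover}}\label{sec:cover}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $m=d^c$ and suppose that \texttt{Cover} fails. By linear programming duality there is a function $\rho\ge0$ that is supported on $F$ and satisfies \eqref{eq:evasive}. Let $f$ be the complex from Proposition~\ref{prop:reg}, and put
\[
h=K_{r-1}\prod_{|s|=r}(f_s-\eps_r).
\]
If $h(x)>0$, then every $x_s$ with $|s|=r$ is the projection of a point of $F$. Since $F$ is an $r$-cylinder, $x\in F$. Corollary~\ref{cor:count} gives $\E h\ge1/2$, while $h\le\exp(2^km_1)$. So
\[
\Pb(F)\ge\tfrac12\exp(-2^km_1)>e^{-d},
\]
a contradiction.

For the last assertion, choose each slice $S$ independently with probability $\min(1,c_S\log(4|V|))$. A given point of $F$ is uncovered with probability at most $1/(4|V|)$. By Markov's inequality, with probability at least $1/2$ the sum of $\Pb(S)+e^{-d}$ over the chosen slices is at most $2e^{-d^c}\log(4|V|)$. Some outcome therefore covers $F$ and obeys this bound.
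\end{proof}

We finish by explaining the choice of covering sets. A \emph{generalized rectangle} is a set $A\times A'$ with $A\subseteq V_s$ and $A'\subseteq V_{[k]\setminus s}$, where $s$ is a proper subset of $[k]$.

\begin{prop}\label{prop:barrier}
Fix $c,d>0$. Suppose that for $k=4$, every $3$-cylinder of density at most $e^{-d}$ satisfies \texttt{Cover} with generalized rectangles in place of slices. Then every tripartite graph with triangle density less than $e^{-d}$ can be made triangle-free by deleting at most a $5e^{-d^c}$ fraction of the pairs between each two parts.
\end{prop}

\begin{proof}
Let the parts be $U_2,U_3,U_4$. Take $V_i=[n]$ for all $i$, and let $n\to\infty$. For $j=2,3,4$ choose $\alpha_j:V_1\times V_j\to U_j$ such that
\[
\Pb(x_1\in X,\ x_j\in Y,\ \alpha_j=u)=\Pb(x_1\in X,\ x_j\in Y)/|U_j|+o(1)
\]
uniformly in $X$, $Y$, and $u$. A random map has this property by the Chernoff bound. The triple $\alpha=(\alpha_2,\alpha_3,\alpha_4)$ is then asymptotically uniform. So the set of $x$ for which $\alpha(x)$ is a triangle is a $3$-cylinder of density at most $e^{-d}$. Let $(c_S)$ be the assumed cover of this set.

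For each generalized rectangle $S$, choose an index $j$ that its partition separates from $1$, and let $\{i,l\}=\{2,3,4\}\setminus\{j\}$. Once $x_i$ and $x_l$ are fixed, the set $S\cap\{\alpha_i=u_i,\alpha_l=u_l\}$ is a product set in $(x_1,x_j)$. Hence
\[
\Pb\big(S\mid\alpha=(u_2,u_3,u_4)\big)=\Pb(S\mid\alpha_i=u_i,\alpha_l=u_l)+o(1).
\]
Let $S$ contribute the weight $c_S\Pb(S\mid\alpha_i=u_i,\alpha_l=u_l)$ to each pair $u_iu_l$. Since $\sum_S c_S\le e^d$, the edges of every triangle receive total weight at least $1-o(1)$. The average weight between any two parts is at most $e^{-d^c}+o(1)$. Now delete the pairs of weight at least $1/4$.
\end{proof}

\end{document}
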